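# The spectrum of a composition operator on $H^p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the spectrum of $C_\phi f=f\circ\phi$ on $H^p$, $1\le p<\infty$, for every holomorphic self-map $\phi$ of the unit disc. No univalence or boundary regularity is assumed. Unless $\phi$ is an automorphism, the spectrum is a disc, a disc together with a geometric sequence, or a disc together with the region between two logarithmic spirals.

## 1. Introduction

Laitila, Nieminen, Saksman and Tylli [LNST] showed that non-compact composition operators on $H^p$ are rigid with respect to the subspaces they fix. The classical measure of their non-compact behaviour is the spectrum, which has been known only for special classes of symbols. We determine it in general, and find that it is equally rigid.

The main earlier results, mostly for $p=2$, are the following.

- Nordgren [N] treated automorphisms, and Caughran and Schwartz [CS] treated power-compact operators.
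- For symbols with an interior fixed point, the spectrum was found by Kamowitz [K] when $\phi$ is analytic across the circle, and by Cowen and MacCluer [CM1] when $\phi$ is univalent. For general symbols, Bourdon and Shapiro [BS] studied the essential spectral radius. Gallardo-Gutiérrez and Matache [GM] proved that the spectrum consists of a connected set containing $0$, the Schröder eigenvalues, and $1$.
- For hyperbolic symbols, Cowen [C] found the spectral radius, circular symmetry and an annulus of eigenvalues. The spectrum was known to be a disc under regularity assumptions [K, C, H].
- For parabolic non-automorphisms of positive step, Cowen [C] conjectured that the spectrum and essential spectrum equal the closed unit disc.
- For parabolic symbols of zero step, he conjectured that the spectrum is a region between two spirals. Bourdon [B2] disproved this while computing spectra for smooth symbols with finitely many contact points. See [B1, G] for other special classes.

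Let $\phi$ be a self-map of $\mathbb D$ that is not an automorphism. Let $\phi_n$ be its iterates, $\tau$ its Denjoy–Wolff point, and $\alpha=\phi'(\tau)$. Put
$$N_n(w)=\sum_{\phi_n(z)=w}\log\frac1{|z|},\qquad \overline{\mathbb D}_r=\{|\lambda|\le r\}.$$
Let $d$ be the hyperbolic distance. If $|\tau|=1$, then $\lim_n d(\phi_n z,\phi_{n+1}z)$ is either positive for all $z$ (*positive step*) or zero for all $z$ (*zero step*). Zero step forces $\alpha=1$.

In the zero step case we use $(\tau+\zeta)/(\tau-\zeta)$ to identify $\mathbb D$ with $\mathbb H=\{z=x+iy:x>0\}$. There $\phi(z)=z+\psi(z)$ with $\operatorname{Re}\psi>0$. Define
$$s(z)=\frac{|\psi(z)|}{x},\qquad \theta_-=\liminf_{s(z)\to0}\arg\psi(z),\qquad \theta_+=\limsup_{s(z)\to0}\arg\psi(z).$$
Let $\varpi$ denote the function $1-|\zeta|^2$ on $\mathbb D$, which is $4x/|1+z|^2$ on $\mathbb H$.

**Theorem.** *Let $1\le p<\infty$, and let $\phi$ be a holomorphic self-map of $\mathbb D$ that is not an automorphism. On $H^p$ the following hold.*

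**A.** *If $\tau\in\mathbb D$, conjugate so that $\tau=0$, and put*
$$\varrho=\limsup_{n\to\infty}\Big(\limsup_{|w|\to1}\frac{N_n(w)}{\varpi(w)}\Big)^{1/n}.$$
*Then $\operatorname{Sp}_e(C_\phi)=\overline{\mathbb D}_{\varrho^{1/p}}$ and $\operatorname{Sp}(C_\phi)=\overline{\mathbb D}_{\varrho^{1/p}}\cup\{1,\alpha,\alpha^2,\dots\}$.*

**B.** *If $|\tau|=1$ and the step is positive, then $\operatorname{Sp}(C_\phi)=\operatorname{Sp}_e(C_\phi)=\overline{\mathbb D}_{\alpha^{-1/p}}$.*

**C.** *If $|\tau|=1$ and the step is zero, put*
$$\varrho=\sup_{\epsilon>0}\ \limsup_{n\to\infty}\Big(\sup_{s(w)\ge\epsilon}\frac{N_n(w)}{\varpi(w)}\Big)^{1/n}.$$
*Then*
$$\operatorname{Sp}(C_\phi)=\overline{\mathbb D}_{\varrho^{1/p}}\ \cup\ \{\exp(-te^{i\theta}):\ t\ge0,\ \theta_-\le\theta\le\theta_+\}.$$
*If $\theta_+=\pi/2$ or $\theta_-=-\pi/2$, then $\varrho=1$ and the spectrum is the closed unit disc.*

Part A removes the extra hypotheses in [K, CM1] and answers Question Q2 of [B1]. Part B proves Cowen's positive step conjecture and settles the hyperbolic case. Part C shows that his zero step conjecture becomes true once a disc is added. We do not determine the essential spectrum in case C.

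Only points where $s$ is small enter $\theta_\pm$, rather than the whole cluster set of $\psi$ at infinity used in [G]. The distinction matters: narrow boundary peaks added to $\psi\equiv1$ can enlarge that cluster set while perturbing $C_\phi$ only compactly.

The proofs use several classical ideas: counting functions [S], rotation of the spectrum by eigenfunctions [C], Abel functions [P, BP], the dichotomy theory of weighted shifts [CL], and Löwner's lemma.

## 2. Preliminaries

Write $T=C_\phi$, $o_n=\phi_n(0)$, $b_a(z)=(a-z)/(1-\bar az)$ and $G(z,a)=-\log|b_a(z)|$. The hyperbolic metric is $|dz|/x$ on $\mathbb H$. Evaluation at $a$ is denoted by $\delta_a$. Its norm is $\varpi(a)^{-1/p}$, attained at the unit vector
$$k_a(z)=\big((1-|a|^2)/(1-\bar az)^2\big)^{1/p}.$$
The function $\log\varpi$ is Lipschitz for $d$. Constants $c,C$ may change from line to line and may always depend on $\phi$ and $p$. Constant symbols are trivial, and we exclude them.

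We use the following standard facts [S, CM2]. For holomorphic $f$, $n\ge0$ and $\nu_f=\frac1{2\pi}\Delta|f|^p$,
$$\|f\circ\phi_n\|^p=|f(o_n)|^p+\int N_n\,d\nu_f. \tag{1}$$
Littlewood's inequality gives $N_n\le G(\cdot,o_n)$. The value $N_n(a)$ is at most the mean of $N_n\circ b_a$ over $|z|=r$ whenever $r<|b_a(o_n)|$. If $|\tau|=1$, then $(1-|o_n|)^{1/n}\to\alpha$, and $T$ has spectral radius $\alpha^{-1/p}$.

Two points lie in the same *grand orbit* if their forward orbits meet. Grand orbits are countable.

**Lemma 1.** *Let $D\ge0$ be an integer and $0<\eta<1/2$. Suppose $N_n(a)>0$ and $|b_a(o_n)|\ge1/2$. There are points $a^0,\dots,a^D$ in distinct grand orbits, with $|b_a(a^i)|\le\eta$ and $N_n(a^i)\ge N_n(a)$, such that the following hold.*

*(i) For every polynomial $P$ of degree at most $D$,*
$$\max_i|k_a(a^i)P(b_a(a^i))|\ge c_{D,\eta}\|\delta_a\|\,\|P\|_\infty.$$

*(ii) Put $B=\prod_{i=0}^D\prod_{j=1}^n b_{a^i}\circ\phi_j$. If $\lambda\neq0$, $f\in H^p$, and $(\lambda-T)f$ vanishes at the zeros of $B$, then*
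$$|f(a^i)|\le C|\lambda|^nN_n(a)^{-1/p}\|f\|.$$

*Proof.* On the circle $|b_a|=\eta(i+1)/(D+1)$, the inequality $N_n\ge N_n(a)$ holds on a set of positive length. Choose $a^i$ there, avoiding the critical values of $\phi_n$ and the grand orbits already used. Lagrange interpolation gives (i).

In (ii), $f$ takes the value $v=\lambda^{-n}f(a^i)$ at every point of $\phi_n^{-1}(a^i)$. If $|v|\le2\|f\|$ we are done, since $N_n(a)\le\log2$. Otherwise apply Jensen's formula to $1-(f/v)^k$, where $k=\lceil p\rceil$. Since $\log(1+t^k)\le Ct^p$, this gives $N_n(a^i)\le C\|f\|^p/|v|^p$. ∎

## 3. Proof of A

Let $|\lambda|^p>\varrho$. Choose $n$, $r<1$ and $M<|\lambda|^{np}$ such that $N_n\le MN_0$ for $|w|>r$. For unit vectors $f\in z^mH^p$, the integral $\int_{|w|\le r}N_0\,d\nu_f$ tends to zero uniformly as $m\to\infty$. This follows by applying (1) to $f(r'z)$ with $r<r'<1$.

Since $N_n\le N_0$, we get $\|T^n|_{z^mH^p}\|<|\lambda|^n$ for large $m$. On $H^p/z^mH^p$ the operator $T$ is triangular, with diagonal $1,\alpha,\dots,\alpha^{m-1}$. Hence $\lambda-T$ is Fredholm, and it is invertible unless $\lambda$ is a power of $\alpha$. Every such power belongs to the spectrum.

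Now suppose that $\lambda-T$ is Fredholm for some $0<|\lambda|<r<\varrho^{1/p}$. We may assume that $\lambda$ is not a power of $\alpha$. Let $D$ be the codimension of its range. For arbitrarily large $n$, there are points $a$ arbitrarily near the circle with
$$N_n(a)^{-1/p}\le r^{-n}\|\delta_a\|. \tag{2}$$

Put $t(z)=\log(1/|z|)$. The Schwarz–Pick lemma for $\phi(z)/z$ gives
$$t(\phi z)\ge t(z)+c\min(t(z),1). \tag{3}$$
Consequently $d(a,\phi_ja)\ge c'j$ for $j\le n$, once $a$ is close enough to the circle. Apply Lemma 1 with a small fixed $\eta$. Then $|B(a^i)|\ge c_D$, independently of $n$ and $a$.

Let $m=\lceil M/t(a)\rceil$, with $M$ a large constant. Choose $P$ of degree at most $D$, with $\|P\|_\infty=1$, so that
$$g=z^mk_aB\,P(b_a)$$
lies in the range. Then $g=(\lambda-T)f$ with $\|f\|\le C$, and $f\in z^mH^p$ by triangularity.

By (3), $|\phi_j(a^i)|^m\le|a^i|^me^{-cMj}$. For large $M$ we therefore have
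$$\lambda f(a^i)=\sum_{j\ge0}\lambda^{-j}g(\phi_ja^i).$$
For the index supplied by Lemma 1(i), this yields
$$|\lambda f(a^i)|\ge|a^i|^m\|\delta_{a^i}\|\Big(c_D-\sum_{j\ge1}|\lambda|^{-j}e^{-cMj}\Big)\ge c\|\delta_a\|,$$
with $M$ fixed independently of $n$ and $a$. But Lemma 1(ii) and (2) give $|f(a^i)|\le C(|\lambda|/r)^n\|\delta_a\|$, a contradiction. Since the essential spectrum is closed and nonempty, A follows. ∎

## 4. Proof of B

If $\alpha<1$, Valiron's theorem gives a holomorphic map $u$ into the upper half-plane with $u\circ\phi=u/\alpha$. Put $\sigma=\log u/\log(1/\alpha)$. If $\alpha=1$, Pommerenke's theorem gives a map $\sigma$ into the upper or lower half-plane with $\sigma\circ\phi=\sigma+1$. See [P] and [CM2, §2.4].

After complex conjugation if necessary, in both cases we have
$$\operatorname{Im}\sigma>0,\qquad \sigma\circ\phi=\sigma+1.$$
Thus $h=e^{2\pi i\sigma}$ is bounded and nonconstant, and multiplication by $h$ commutes with $T$. Every eigenvalue therefore has infinite multiplicity. When $\alpha<1$, the functions $u^\gamma$ with $|\operatorname{Re}\gamma|<1/p$ show that $1<|\lambda|<\alpha^{-1/p}$ consists of eigenvalues. It remains to exclude that $\lambda-T$ is Fredholm for some $0<|\lambda|<1$.

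Suppose it is. Then it is injective. Multiplication by $h$ acts on its finite-dimensional cokernel, so $q(h)H^p$ lies in its range for some polynomial $q\ne0$. The operator $R=(\lambda-T)^{-1}q(h)$ is bounded and commutes with $T$ and $h$.

Call $c\in h(\mathbb D)$ *admissible* if $q(c)\neq0$, $c$ is not a critical value of $h$, and $h-c$ has no singular inner factor. By Rudin's extension of Frostman's theorem [R], all values outside a set of logarithmic capacity zero are admissible.

Fix an admissible $c$, and let $\mathcal O=h^{-1}(c)$. By Beurling's theorem,
$$Y=H^p/\overline{(h-c)H^p}$$
is the space of restrictions of $H^p$ functions to $\mathcal O$. Both $T$ and $R$ act on $Y$, and $R/q(c)$ inverts $\lambda-T$ there.

Let $M_t$ be multiplication by $e^{it\sigma}$ on $Y$, for $0\le t\le2\pi$. Then $M_tM_{2\pi-t}=c$ and $TM_t=e^{it}M_tT$. So the spectrum of $T$ on $Y$ misses the whole circle of radius $|\lambda|$. Let $Y=Y_-\oplus Y_+$ be the Riesz decomposition inside and outside that circle. Its projections commute with every $M_t$. Moreover,
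$$Y_-=\{v:\ |\lambda|^{-n}\|T^nv\|\to0\}$$
is invariant under multiplication by $H^\infty$.

For $a\in\mathcal O$, the bounded function $g_a(z)=(h(z)-h(a))/(z-a)$ restricts to $h'(a)e_a$, where $e_a$ is the indicator of $\{a\}$. Write $e_a=v_-+v_+$. The relations with $M_t$ show that $T^nv_-$ is supported on $\{\sigma=\sigma(a)-n\}$. Likewise, $(T|_{Y_+})^{-n}v_+$ is supported on $\{\sigma=\sigma(a)+n\}$. The two Neumann series therefore give
$$\chi(a):=\frac{\lambda\,(Rg_a)(a)}{q(h(a))\,h'(a)}=v_-(a).$$
Since $v_-(a)e_a=e_av_-\in Y_-$, we have $\chi(a)=1$ if $e_a\in Y_-$, and $\chi(a)=0$ otherwise. The formula defines $\chi$ as a meromorphic function on $\mathbb D$, independent of $c$. It takes values in $\{0,1\}$ on an uncountable set, so it is identically $0$ or identically $1$.

The $e_a$ span a dense subspace of $Y$, as one sees by multiplying any $f\in H^p$ by the tails of the Blaschke product of $\mathcal O$. Thus $\chi\equiv1$ would give $Y_-=Y$, contradicting $T1=1$.

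Hence $\chi\equiv0$. Invariance under $H^\infty$ now gives $Y_-=0$, so $T$ is invertible on $Y$. It follows that $\phi$ maps $\mathcal O=\phi^{-1}(\mathcal O)$ bijectively onto itself, for every admissible $c$.

The set of points not having exactly one preimage under $\phi$ therefore contains no nondegenerate continuum. By the open mapping theorem, $\phi$ is univalent. Its image is then simply connected, so it equals $\mathbb D$. Thus $\phi$ is an automorphism, a contradiction. ∎

## 5. Proof of C in the sectorial case

We work in $\mathbb H$ and keep the same names for transplanted functions. Here
$$\|f\|^p=\frac1\pi\int|f(iy)|^p\frac{dy}{1+y^2}.$$

The following facts hold for every map of zero step. We have $\psi(z)/z\to0$ nontangentially, $s(\phi_nz)\to0$ for all $z$, and $d(z,\phi z)\le s(z)$. The Schwarz–Pick lemma gives $|\psi'|\le\operatorname{Re}\psi/x$. Hence $\log s$ is $2$-Lipschitz for $d$, and both $s$ and $\operatorname{Re}\psi/x$ are nonincreasing in $x$. In particular, the distance from $o_n$ to $\{s\ge\epsilon\}$ tends to infinity, and Littlewood's inequality gives $\varrho\le1$.

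In the rest of this section assume $-\pi/2<\theta_-\le\theta_+<\pi/2$.

### 5.1. The region of small step

**Lemma 2.** *Put $\ell=1/s$. For large $\ell_0$, the sets $U=\{\ell>\ell_0\}$ and $V=\{\ell>\ell_0/2\}$ have these properties.*

*(a) On $V$ we have $\operatorname{Re}\psi\ge c|\psi|$, $\ c\le x\,\partial_x\log\ell\le2$, and $\ell\circ\phi\ge\ell+c$. Moreover $U=\{x>X(y)\}$ with $X$ positive and Lipschitz.*

*(b) There is a holomorphic $\sigma$ on $\mathbb H$ with $\sigma\circ\phi=\sigma+1$. It is univalent on $V$, and $\sigma'\psi=1+O(s)$ there. In the coordinate $w=u+it=\sigma(z)$, the set $U$ becomes $\Omega=\{u>H(t)\}$ with $H$ Lipschitz. On $\overline\Omega$,*
$$\ell\asymp1+u-H(t),\qquad \frac{|dz|}x\asymp\frac{|dw|}\ell,\qquad d(z,z')\le C\log(2+|w-w'|). \tag{4}$$

*(c) Let $m_-$ and $m_+$ be the lower and upper limits of the slopes $(H(t')-H(t))/(t'-t)$ as $t'-t\to\infty$. Then $\tan\theta_-\le m_-\le m_+\le\tan\theta_+$.*

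*Proof.* (a) The first inequality follows from our assumption on $\theta_\pm$. Next, there is $k<1$ with $|\psi'|\le k\operatorname{Re}\psi/x$ wherever $s$ is small. Otherwise, functions $\psi(iy_j+x_j\zeta)/|\psi(z_j)|$ with $s(z_j)\to0$ would converge to an automorphism of $\mathbb H$ whose arguments lie in $[\theta_-,\theta_+]$, which is impossible.

This gives the bounds on $\partial_x\log\ell$. It also gives
$$\log\ell(\phi z)-\log\ell(z)=\operatorname{Re}\psi/x-\operatorname{Re}\psi'+O(s^2)\ge cs.$$
Since $|\partial_y\log\ell|\le1/x$, both $U$ and $V$ lie to the right of positive Lipschitz graphs.

(b) Taylor's formula gives $\phi'\psi/(\psi\circ\phi)=1+O(s^2)$. By (a), $\sum_js(\phi_jz)^2=O(s(z))$ on $V$. Hence
$$\sigma':=\lim_n\frac{\phi_n'}{\psi\circ\phi_n}=\frac{1+O(s)}{\psi}$$
exists on the simply connected domain $V$. For a primitive $\sigma$, the function $\sigma\circ\phi-\sigma$ is constant and equals $1+O(s)$, so it equals $1$. The functional equation extends $\sigma$ to $\mathbb H$.

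In the local coordinate $w$ we have $|\nabla\ell|\le C$ and $\partial_u\ell\ge c$. The trajectories of $\dot z=1/\sigma'$ therefore stay in $V$ for all positive time. Their directions stay in a fixed closed subsector of $\mathbb H$, and they tend to infinity. Each eventually remains in one fixed, slightly wider, translated sector contained in $V$. On this convex set $\operatorname{Re}\sigma'>0$, so $\sigma$ is injective there. Since the flow is injective and translates $\sigma$, the function $\sigma$ is injective on $V$.

The relation $|dz|/x\asymp|dw|/\ell$ shows that a straight segment in the $w$-plane lifts as long as $\ell\ge\ell_0$. The gradient bounds now give the form of $\Omega$ and the first relation in (4). For the last one, join $w$ to $w'$ by moving a distance $C|w-w'|$ to the right, then across, then back.

(c) Fix $t_0$ and a large $\Lambda$. Let $Q=\{w\in\overline\Omega:t_0\le t\le t_0+\Lambda,\ \ell\le\Lambda\}$. Its side $\ell=\Lambda$ has bounded hyperbolic diameter. Let $x_*$ be a value of $x$ on that side. Since $\partial_u\log x\asymp\partial_u\log\ell$, on $Q$ we have
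$$c\log(\Lambda/\ell)-C\le\log(x_*/x)\le C\log(\Lambda/\ell)+C.$$
Follow a curve $x=\text{const}$ upward from the point where $t=t_0$ and $\ell=\Lambda/\log\Lambda$. Along it $\log(\Lambda/\ell)\asymp\log\log\Lambda$. So it crosses $Q$, stays within $o(\Lambda)$ of $\partial\Omega$, and has $s=o(1)$. Its slope is $du/dt=\tan(\arg\psi+o(1))$. This proves (c). ∎

Put
$$\Sigma=\overline{\mathbb D}_{\varrho^{1/p}}\cup\{e^{-\kappa(1+im)}:\ \kappa\ge0,\ m_-\le m\le m_+\}.$$

### 5.2. The disc lies in the spectrum

Otherwise there are resolvent points $\lambda,\mu$ and a number $r$ with $0<|\lambda|<|\mu|<r<\varrho^{1/p}$. For some $\epsilon\le1/\ell_0$ and arbitrarily large $n$, there are points $a$ satisfying (2) and $s(a)\ge2\epsilon$.

Consider any $a$ with $s(a)\ge\epsilon$. Write $a_j=\phi_j(a)$, and let $l$ be the last index with $s(a_l)\ge\epsilon$. Monotonicity in $x$ gives $\operatorname{Re}\psi\ge c\epsilon x$ on $\{s\ge\epsilon\}$. Hence $d(a,a_j)\ge c\min(j,l+1)$. For $j>l$, Lemma 2(a) gives $s(a_j)\le C/(j-l)$, so $d(a,a_j)\ge\frac12\log(j-l)-C$. For a small fixed $\eta$ it follows that
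$$\sum_{j=1}^lG(a,a_j)\le C,\qquad \sum_{j=1}^nG(z,\phi_jz')\le C\sqrt n\quad\text{if }|b_a(z)|,|b_a(z')|\le\eta. \tag{5}$$

We first reduce to $l=0$. Apply Lemma 1 with $D=0$ and rename $a^0$ as $a$. If $l\ge1$, solve
$$(\mu-T)f=g:=k_aB\prod_{j=1}^{l-1}b_{a_j}.$$
Then $g(a)=\mu f(a)-\mu^{1-l}f(a_l)$. By (5) and Lemma 1,
$$e^{-C\sqrt n}\|\delta_a\|\le C(|\mu|/r)^n\|\delta_a\|+C|\mu|^{-l}\|\delta_{a_l}\|.$$
Since $N_{n+l}(a_l)\ge N_n(a)$, for large $n$ this gives
$$N_{n+l}(a_l)^{-1/p}\le|\mu|^{-n-l}\|\delta_{a_l}\|,$$
which also holds if $l=0$. So we may assume (2), with $r=|\mu|$ and $l=0$.

Now apply Lemma 1 with a large fixed $D$. Put $m=\lfloor n^{3/4}\rfloor$ and
$$g=k_aB\,P(b_a)\prod_{i=0}^D\prod_{j=1}^{2m}b_{\phi_j(a^i)},\qquad f=(\lambda-T)^{-1}g.$$
Choose $P$ of degree at most $D$, with $\|P\|_\infty=1$, so that $f(\phi a^i)=0$ for $1\le i\le D$. For all $i$ and $1\le j\le2m$ we have $f(\phi_ja^i)=\lambda^{j-1}f(\phi a^i)$.

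Thus $f$ vanishes at the $Dm$ distinct points $\phi_j(a^i)$ with $1\le i\le D$ and $m<j\le2m$. Since $s(a_j)\le C/j$, these points lie within a distance of $\phi_m(a^0)$ that is bounded independently of $D$ and $n$. Dividing out these zeros gives
$$|\lambda|^{m-1}|f(\phi a^0)|=|f(\phi_ma^0)|\le Ce^{-cDm}\|T\|^m\|\delta_a\|.$$
Fix $D$ so large that this implies $|f(\phi a^0)|\le Ce^{-m}\|\delta_a\|$. Lemma 1(ii) then gives
$$|g(a^i)|\le C\big(e^{-m}+(|\lambda|/r)^n\big)\|\delta_a\|\quad\text{for all } i.$$
But Lemma 1(i) and (5) give $\max_i|g(a^i)|\ge e^{-C\sqrt n}\|\delta_a\|$, a contradiction.

If $\varrho=1$, this finishes the sectorial case. From now on assume $\varrho<1$.

### 5.3. The spectrum lies in $\Sigma$

The points $\lambda\notin\Sigma$ with $|\lambda|\le1$ are exactly the numbers $e^{-\beta}$, $\beta=\kappa+i\nu$, with
$$\kappa\ge0,\qquad e^{-\kappa}>\varrho^{1/p},\qquad \nu<\kappa m_-\le\kappa m_+<\nu+2\pi.$$
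These conditions define a convex set meeting $\kappa=0$, so $\mathbb C\setminus\Sigma$ is connected. Boundary points of the spectrum are approximate eigenvalues. It therefore suffices to show that each such $\lambda-T$ is bounded below.

Let $f$ be a polynomial in the disc variable, and $g=(\lambda-T)f$. Regard both as functions of $w$ on $\overline\Omega$. Let $\Gamma_v=\partial\Omega+v$, oriented upward, and
$$\mathcal K(\omega)=\frac{e^{\beta\omega}}{1-e^{-2\pi i\omega}}.$$
Take $w\in\Gamma_v$ with $1\le v\le2$. The inequalities for $\nu$ imply that $\mathcal K(\omega-w)$ decays exponentially between $\Gamma_{v-1/2}$ and $\Gamma_{v+1/2}$. On these two curves it is bounded by $Ce^{-c|\omega-w|}$. Since $\mathcal K(\omega+1)=\mathcal K(\omega)/\lambda$, the residue theorem gives
$$f(w)=-\frac1\lambda\int_{\Gamma_{v-1/2}}\mathcal K(\omega-w)g(\omega)\,d\omega.$$

By (4), $\varpi(w)/\varpi(\omega)\le(2+|w-\omega|)^C$. Let $Z=\{1\le u-H(t)\le2\}$. Young's inequality gives the first estimate in
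$$\int_Z|f|^p\varpi\,dA_w\le C\int_{0\le u-H\le2}|g|^p\varpi\,dA_w\le C\|g\|^p. \tag{6}$$
For the second, the band lies in $X(y)\le x\le CX(y)$, and there $\varpi\,dA_w\asymp dx\,dy/(x|1+z|^2)$. So it follows from the radial maximal theorem applied to $g/(1+z)^{2/p}$ in the Hardy space of the half-plane.

Choose a smooth $0\le\chi\le1$ that equals $1$ for $u-H\ge2$ and vanishes for $u-H\le1$ and off $U$. We can take its first and second $w$-derivatives bounded. Fix $\varrho^{1/p}<r<|\lambda|$ and a large $n$, and put $G_n=G(\cdot,o_n)$. Then $\chi=1$ near $o_n$, and
$$N_n\le r^{np}N_0+\chi G_n.$$
On $Z$ we have $|\Delta_w(\chi G_n)|\le C_n\varpi$. Green's formula gives
$$|f(o_n)|^p+\int\chi G_n\,d\nu_f=\frac1{2\pi}\int_Z|f|^p\Delta_w(\chi G_n)\,dA_w.$$
There is no boundary term. Indeed, in disc coordinates the support of $\chi$ meets the circle only at $\tau$. Near $\tau$ we have $\chi G_n=O(|\zeta-\tau|)$ and $\nabla(\chi G_n)=O(1)$. Cutting off smoothly at distance $\epsilon$ from $\tau$ therefore contributes $O(\epsilon)$.

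By (1) and (6), $\|T^nf\|\le r^n\|f\|+C_n\|g\|$. Also $\|\lambda^nf-T^nf\|\le C_n\|g\|$. Since $r<|\lambda|$, we get $\|f\|\le C\|g\|$, and density of the polynomials finishes the proof.

### 5.4. The two extreme spirals

Let $\lambda$ lie in the unbounded component of the resolvent set. Then $(\lambda-T)^{-1}$ preserves each closed invariant subspace $e^{-\xi z}H^p$, $\xi\ge0$. So we can solve
$$(\lambda-T)(e^{-\xi z}f)=e^{-\xi z}k_a$$
with $\|f\|\le C$, uniformly in $a$ and $\xi$. Evaluate at $a\in U$ and use $\|\delta_{\phi a}-\delta_a\|\le Cs(a)\|\delta_a\|$. This gives
$$1\le C\big(|\lambda-e^{-\xi\psi(a)}|+s(a)\big).$$
Thus the spirals $\exp(-te^{i\theta_\pm})$ miss the unbounded component, and by §5.3 they lie in $\Sigma$. Taking $t$ small and using Lemma 2(c), we conclude that $m_\pm=\tan\theta_\pm$.

If $m_-=m_+$, every point of the spiral outside $\overline{\mathbb D}_{\varrho^{1/p}}$ is a limit of points of $\mathbb C\setminus\Sigma$. It is not in the unbounded resolvent component, so it is in the spectrum. This finishes that case.

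### 5.5. Between the spirals

Let $m_-<m<m_+$, $\kappa>0$, $\beta=\kappa(1+im)$, and $\lambda=e^{-\beta}$ with $|\lambda|>\varrho^{1/p}$. We show that $\lambda\in\operatorname{Sp}(T)$.

Let $m'$ be the upper limit of the slopes of $H$ over long subintervals of $(-\infty,0]$. Let $m''$ be their lower limit over long subintervals of $[0,\infty)$. Since the spectrum is closed, we may assume $m\ne m',m''$.

**Case 1: $m'<m<m''$.** Here $H(t)-mt\ge c|t|-C$. Hence $E=e^{-\beta\sigma}$ satisfies $\nu_E(U)<\infty$. Since $E\circ\phi=\lambda E$, every Borel set $W$ satisfies
$$\int_{\phi_n^{-1}(W)}N_0\,d\nu_E=|\lambda|^{-np}\int_WN_n\,d\nu_E.$$
For $W=U$ this is finite for each $n$. For $W=\phi^{-1}(U)\setminus U$ it is summable in $n$, because $|\lambda|^p>\varrho$. Every orbit enters $U$, so $E\in H^p$ by (1). Thus $\lambda$ is an eigenvalue.

**Case 2: $m<m'$ or $m>m''$.** There are $c>0$ and arbitrarily long intervals $[t_1,t_1']$ and $[t_2',t_2]$, with $t_1'\le t_2'$, on which the slopes of $H$ are at least $m+c$ and at most $m-c$, respectively. If $m<m'$, choose the second interval first, and then the first far to its left. The other case is symmetric. All limits below are taken along a sequence of such pairs whose lengths tend to infinity.

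Let $t_0$ maximize $H(t)-mt-Q(t)$ on $[t_1,t_2]$, where
$$Q(t)=\sqrt{t-t_1}+\sqrt{t_2-t}.$$
The maximum exceeds both endpoint values by amounts tending to infinity. Since $H$ is Lipschitz and $Q$ is smallest at the endpoints, $|t_i-t_0|\to\infty$ for $i=1,2$. Therefore
$$\tilde\beta=\kappa\big(1+i(m+Q'(t_0))\big)\to\beta.$$
Put $w_j=H(t_j)+it_j$ and $z_0=x_0+iy_0=\sigma^{-1}(w_0)$. Let $\gamma$ be the arc of $\partial\Omega$ from $w_1$ to $w_2$. Concavity of the two square roots gives
$$\operatorname{Re}\tilde\beta(w-w_0)\le0\ \text{ on }\gamma,\qquad \operatorname{Re}\tilde\beta(w_j-w_0)\le-\tfrac\kappa2|t_j-t_0|^{1/2}\quad(j=1,2). \tag{7}$$

Suppose $\lambda$ is a resolvent point. For $g\in H^p$, put $f=(e^{-\tilde\beta}-T)^{-1}g$. Cauchy's theorem, (4) and (7) give
$$\int_\gamma e^{\tilde\beta(w-w_0)}g\,dw=e^{-\tilde\beta}\Big(\int_{w_1}^{w_1+1}-\int_{w_2}^{w_2+1}\Big)e^{\tilde\beta(w-w_0)}f\,dw=o\big(\|\delta_{z_0}\|\,\|g\|\big). \tag{8}$$

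Rescale by $\zeta=(z-iy_0)/x_0$. The boundary of $U$ becomes the graph of a uniformly Lipschitz function $\tilde X$ with $\tilde X(0)=1$. For $\rho=C(1+|y|)$, Lemma 2(a) gives, in the new coordinate,
$$\ell_0\big(\rho/\tilde X(y)\big)^c\le\ell(\rho+iy)\le C\ell(\rho)\le C\rho^2.$$
Hence $\tilde X(y)\ge c(1+|y|)^{-C}$. Since $|dw|\asymp|d\zeta|/\operatorname{Re}\zeta$ on this graph, the ends of $\gamma$ tend to infinity in the $\zeta$-plane.

For a large fixed $M$, define
$$\Psi(\zeta)=e^{\tilde\beta(\sigma(z)-w_0)}\,x_0\sigma'(z)\Big(\frac{1+z}{1+z_0}\Big)^{2/p}(1+\zeta)^{-M}.$$
Then $|\Psi|\le C(1+|\zeta|)^{-2}$ on $\gamma$. Along a subsequence, the rescaled domains converge to a Lipschitz graph domain $U_\infty$ with closure in $\mathbb H$. Since $V$ contains a fixed hyperbolic neighbourhood of $\overline U$, we may also assume that $\Psi$ converges to a function $\Psi_\infty$ holomorphic near $\overline{U_\infty}$.

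For $\operatorname{Re}\omega<0$, apply (8) to
$$g=\Big(\frac{1+z}{1+z_0}\Big)^{2/p}(1+\zeta)^{-M}(\zeta-\omega)^{-1},$$
which has $\|g\|\le C_\omega/\|\delta_{z_0}\|$. Dominated convergence gives
$$\int_{\partial U_\infty}\frac{\Psi_\infty(\zeta)}{\zeta-\omega}\,d\zeta=0.$$
By analytic continuation this holds for all $\omega$ to the left of $\partial U_\infty$. By the jump formula, the integral equals $\pm2\pi i\Psi_\infty(\omega)$ in $U_\infty$. So $\Psi_\infty$ is bounded on each set at positive Euclidean distance from $\partial U_\infty$.

On the other hand, the points corresponding to $w_0+u$, $u\ge1$, stay at distance at least $c$ from the rescaled boundary. By (4), they stay in a compact set for each fixed $u$, and there $|\Psi|\ge e^{\kappa u}(2+u)^{-C}$. This contradicts the boundedness of $\Psi_\infty$ and completes the sectorial case. ∎

## 6. Proof of C in the tangential case

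By complex conjugation we may assume $\theta_+=\pi/2$. We must show that $\varrho=1$ and that the spectrum is the closed unit disc. The idea is that surjectivity of $\lambda-T$ makes a lower bound on jets propagate along orbits and spread towards the boundary. This will force positive step.

### 6.1. Near-translations

There are points $z_k$ with $s(z_k)=1$ and $\arg\psi(z_k)\to\pi/2$. Otherwise $v=\pi/2-\arg\psi$ is at least $c>0$ on $\{s=1\}$. On $\{s<1\}$, the harmonic function
$$v+\epsilon\log|(1+z)(1+1/\psi)|$$
tends to $+\infty$ at $i\mathbb R\cup\{\infty\}$. The minimum principle, with $\epsilon\to0$, would give $v\ge c$ there. This contradicts $\theta_+=\pi/2$.

By normality,
$$\frac{\phi(iy_k+x_k\zeta)-iy_k}{x_k}\longrightarrow\zeta+i\quad\text{locally uniformly on }\mathbb H. \tag{9}$$
No subsequence of $(z_k)$ converges in $\mathbb H$ or tends to infinity nontangentially. Thus $x_k/|1+z_k|\to0$. It follows that $\varpi(\phi_nz)/\varpi(z)\to1$ for each $n$, uniformly for $z$ within bounded hyperbolic distance of $z_k$. Since $N_n(\phi_nz_k)\ge N_0(z_k)$, we obtain $\varrho=1$.

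If $\phi$ is inner, then $\|T^nf\|^p\ge\frac12(1-|o_n|)\|f\|^p$. So $T$ has no approximate eigenvalues in $\mathbb D$. As $T$ is not invertible, its spectrum is the closed unit disc.

Assume from now on that $\phi$ is not inner and that $\lambda-T$ is onto for some $0<|\lambda|<1$. We derive a contradiction.

### 6.2. Jets

We return to the disc and write $a_j=\phi_j(a)$. For $L\in(H^p)^*$, write $LT=L\circ T$ and $(uL)(f)=L(uf)$. Surjectivity gives
$$\|L\|\le C\|L(\lambda-T)\|. \tag{10}$$
Let $J_K(a)$ be the $K$-dimensional annihilator of $b_a^KH^p$. Then $J_K(a)T\subset J_K(a_1)$ and $\operatorname{dist}(L,J_K(a))=\|b_a^KL\|$. Define
$$\gamma_{K,n}(a)=\min\{\|LT^n\|:\ L\in J_K(a),\ \|L\|=1\}.$$

If $u$ is holomorphic near $\{|b_a|\le r\}$ and $L\in J_K(a)$, then
$$\|uL\|\le r^{-K}\|L\|\sup_{|b_a|\le r}|u|. \tag{11}$$
To see this, write $u=\sum u_jb_a^j$. The function $r^{-K}\sum r^{|j-K|}r^ju_jb_a^j$ has the same $K$-jet. It obeys the stated bound on $\mathbb D$, because $r^{|j-K|}$ are the Fourier coefficients of a modulated Poisson kernel.

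Points are *$S$-separated* if their mutual hyperbolic distances are at least $S$.

**Lemma 3.** *There are $0<\vartheta<1$ and $C_0\ge1$ such that, for all $K$ and $l$, the following holds with some $S=S(K,l)$. If $a_0,\dots,a_{l-1}$ are $S$-separated and $L\in J_K(a)$, then $y_j=|\lambda|^{-j}\|LT^j\|$ satisfies*
$$y_k\le C_0\big(\vartheta^ky_0+\vartheta^{l-k}y_l\big),\qquad 0\le k<l.$$

*Proof.* We first show that for large $S$, all $L_j\in J_K(a_j)$ and $|c_j|\le1$ satisfy
$$\Big\|\sum_{j<l}c_jL_j\Big\|\le2\Big\|\sum_{j<l}L_j\Big\|. \tag{12}$$
For unimodular $c_j$, Pick's theorem gives $u$ with $u(a_j)=c_j$ and $\|u\|_\infty\le1+o(1)$ as $S\to\infty$, since the normalized Pick matrix is asymptotically diagonal. The Schwarz–Pick lemma and (11) give $\|(u-c_j)L_j\|=o(1)\|L_j\|$. Hence
$$\Big\|\sum c_jL_j\Big\|\le(1+o(1))\Big\|\sum L_j\Big\|+o(1)\max_j\|L_j\|.$$
By convexity this extends to $|c_j|\le1$. Taking the supremum over $(c_j)$ absorbs the last term and proves (12).

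Now put $t_j=\vartheta^{|j-k|}$ and $\Lambda=\sum_{j<l}t_j\lambda^{-j}LT^j$. Summation by parts, (10) and (12) give
$$\|\Lambda\|\le C\big(t_0y_0+t_{l-1}y_l+2(\vartheta^{-1}-1)\|\Lambda\|\big),$$
with $C$ independent of $K$ and $l$. Choose $\vartheta$ close to $1$ and use $y_k\le2\|\Lambda\|$. ∎

We also use the following *rescaling principle*. Suppose a self-map $\Phi$ satisfies $1-|\Phi(\xi)|\asymp1-|\xi|$ on hyperbolic balls of radii tending to infinity, whose centres $z$ tend to the circle. Rescale by Euclidean similarities that send $z$ and $\Phi(z)$ to $1$, and their nearest boundary points to $0$. Every limit is a self-map $\Psi$ of $\mathbb H$ with $\Psi(1)=1$ and $\operatorname{Re}\Psi\le C\operatorname{Re}\zeta$. By the Herglotz representation, $\Psi$ is the identity.

**Lemma 4.** *Fix $n$ and $c>0$, put $\Phi=\phi_n$, and suppose $\gamma_{K,n}(a)\ge c$. With constants independent of $K$ and $a$:*

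*(i) $1-|\Phi(z)|\asymp1-|z|$ on $\{|b_a|\le1-C/K\}$.*

*(ii) There is $0<\epsilon\le1$ with the following property. If $K$ is large and $a$ is close enough to the circle, depending on $K$, then $q=(b_{\Phi(a)}\circ\Phi)/b_a$ satisfies $\|q^ML\|\ge\frac12\|L\|$ for $L\in J_K(a)$ and $0\le M\le\epsilon K$.*

*Proof.* On the set in (i),
$$\operatorname{dist}(\delta_z,J_K(a))=|b_a(z)|^K\|\delta_z\|\le e^{-C}\|\delta_z\|.$$
For large $C$ this gives $\frac c2\|\delta_z\|\le\|\delta_{\Phi z}\|\le\|T^n\|\,\|\delta_z\|$, which is (i).

Let $r=1-C'/K$ with $C'$ much larger than $C$, and let $\Delta=\{|b_a|\le r\}$. The rescaling principle gives $|\Phi'|\asymp1$ and $|\arg(z\Phi'/\Phi)|\le1/10$ on $\Delta$. This set is a Euclidean disc of small diameter, so $|\Phi(z)-\Phi(a)|\ge c|z-a|$ there.

Together with (i) and the identity $|1-\bar az|^2=|z-a|^2+\varpi(a)\varpi(z)$, this gives
$$1-|b_{\Phi(a)}\circ\Phi|^2\le C(1-|b_a|^2)\quad\text{on }\Delta.$$
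So $q$ has no zeros in $\Delta$, and $-C/K\le\log|q|\le0$ there by the minimum principle.

In the coordinate $\zeta=b_a$, write $\log q(\zeta)=\log q(r\zeta)+v(\zeta)$. The first term has real part $O(1/K)$ on $\mathbb D$. Interior derivative estimates give $v=O(1/K)$ for $|\zeta|\le r^2$. By (11), multiplication by $v$ has norm $O(1/K)$ on $J_K(a)$. Hence multiplication by $q^{-M}$ has norm at most $e^{CM/K}$ there, which proves (ii). ∎

### 6.3. Good points spread

Fix $n$ with $8C_0^2\vartheta^n\le1$. Given $K$, call $a$ *good* if $\gamma_{K,n}(a)\ge|\lambda|^n$.

**Proposition 5.** *There is $c_0>0$, and for each $R$ an integer $N\ge2$, such that for every large $K$ the following holds with some $S$. Let $a$ be good.*

*(i) If $k\le N+n$ and $a_0,\dots,a_k$ are $S$-separated, then $\gamma_{K,1}(a_k)\ge c_0$.*

*(ii) If $0,a_0,\dots,a_{N+n}$ are $S$-separated, then every point within distance $R$ of $a_N$ is good.*

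*Proof.* Suppose $\gamma_{K,m}(a)\ge|\lambda|^m$ for some $m\ge n$. In the notation of Lemma 3, $y_m\ge y_0$. One application of that lemma gives $y_0\le2C_0y_k$ for $k\ge m$. A second gives $y_k\le2C_0\vartheta^jy_{k+j}$. The map $L\mapsto LT^k$ is injective, hence onto $J_K(a_k)$. Therefore
$$\gamma_{K,j}(a_k)\ge\frac{|\lambda|^j}{2C_0\vartheta^j}\qquad(k\ge m,\ j\ge1), \tag{13}$$
provided $a_0,\dots,a_{k+j-1}$ are sufficiently separated. This proves (i) for $k\ge n$. For $k<n$, goodness directly gives $\gamma_{K,1}(a_k)\ge|\lambda|^n/\|T\|^{n-1}$.

For (ii), put $b=4|\lambda|^n$. By (13), $\gamma_{K,n}(a_k)\ge b$ for $k\ge n$. Take $\epsilon$ from Lemma 4 with $c=b$, and let $M=\lfloor\epsilon K\rfloor$. For $L\in J_{K+M}(a_n)$ put
$$L_j=LT^{jn},\qquad L_j^\flat=b_{a_{(j+1)n}}^M\,L_j\in J_K(a_{(j+1)n}).$$
Then $L_{j+1}^\flat=(q^ML_j^\flat)T^n$, with $q$ taken at $a_{(j+1)n}$. Also, $\|L_j^\flat\|$ is the distance from $L_j$ to $J_M(a_{(j+1)n})$, and $M\le K$. Hence
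$$\|L_j^\flat\|\le\frac2b\|L_{j+1}^\flat\|,\qquad \|L_j\|\le\frac1b\|L_{j+1}\|+C\|L_j^\flat\|.$$
Iterating gives $\|L\|\le C'(2/b)^j\|L_j\|$, with $C'$ independent of $K$ and $j$. Choose $j_0$ with $2^{j_0}\ge C'$. Then
$$\gamma_{K+M,\,nj_0}(a_n)\ge|\lambda|^{nj_0}.$$
Applying (13) again, $\gamma_{K+M,n}(a_k)\ge b$ for $k\ge n+nj_0$.

So $nj_0$ further steps replace $K$ by $K+\lfloor\epsilon K\rfloor$. Given any constant $C_R$, finitely many repetitions produce $N$, independent of $K$, such that $\gamma_{K',n}(a_N)\ge b$ for some $K'\ge C_RK$. Only the points $a_0,\dots,a_{N+n}$ and finitely many values of $S$ are involved.

Finally, let $d(z,a_N)\le R$ and $L\in J_K(z)$. For suitable $C_R$, (11) with $r=1/2$ gives
$$\operatorname{dist}(L,J_{K'}(a_N))=\|b_{a_N}^{K'}L\|\le2^{-K}\|L\|.$$
Thus $z$ is good when $K$ is large. ∎

### 6.4. The step must be positive

Pass to a subsequence along which the points $z_k$ of §6.1 converge to a point of the circle. Choose a different boundary point $\zeta_0$ at which $\phi$ has a radial limit in $\mathbb D$.

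On $E=\{\gamma_{K,1}\ge c_0\}$ we have $1-|\phi(z)|\le C(1-|z|)$, with $C$ independent of $K$. By the Julia–Carathéodory theorem, $E$ stays away from $\zeta_0$. Identify $\mathbb D$ with $\mathbb H$ afresh, sending $\zeta_0$ to $\infty$ and $0$ to $1$. Then $E\subset\{|z|<R_0\}$, with $R_0$ independent of $K$. All good points lie in $E$.

If $z\in E$ and $|\phi(z)|\le2R_0$, then $\operatorname{Re}\phi(z)\asymp\operatorname{Re}z$. Moreover, Lemma 4(i) and the rescaling principle give
$$\phi(z+\zeta\operatorname{Re}z)=\phi(z)+(\zeta+o(1))\operatorname{Re}\phi(z), \tag{14}$$
locally uniformly for $\operatorname{Re}\zeta>-1$, as $K\to\infty$ and $\operatorname{Re}z\to0$.

Call $e$ a *base* if the straight segment $[e,\phi(e)]$ consists of good points and $\operatorname{Im}\phi(e)>\operatorname{Im}e$. Put $I(e)=[\operatorname{Im}e,\operatorname{Im}\phi(e)]$. Let $\omega(z,I)$ be the harmonic measure of $iI$ in $\mathbb H$.

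**Lemma 6.** *There are $N$, $K$, $C_N$ and $\eta_0>0$ with the following property. Suppose $e$ is a base, $\omega(z,I(e))\ge0.8$, and $\eta:=\operatorname{Re}e/\operatorname{Re}z\le\eta_0$. Then $d(z,\phi z)\ge\log(8/3)$. Moreover, there is a base $e'$ such that $z'=\phi_N(z)$ satisfies*
$$\operatorname{Re}e'/\operatorname{Re}z'\le\eta/4,\qquad \omega(z',I(e'))\ge\omega(z,I(e))-C_N\sqrt\eta.$$

*Proof.* The parameters are chosen in the order $R,N,K,S,\eta_0$. Constants without a subscript are independent of all of them. Write $h=\operatorname{Re}e$ and $I=I(e)$. The assumption on $\omega$ gives $\operatorname{Im}z\in I$ and $\operatorname{Re}z\le|I|$. Hence $h\le\eta|I|\le2R_0\eta$.

*Step 1: the images of the segment.* Parametrize $[e,\phi e]$ affinely by $\Gamma(t)$, $0\le t\le1$, and set $\Gamma(t+1)=\phi(\Gamma(t))$. We claim that for $0\le t\le N+n+1$ we have $\Gamma(t)\in E$ and, away from the integers,
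$$\operatorname{Re}\Gamma\asymp_Nh,\qquad \frac{|\Gamma'|}{\operatorname{Re}\Gamma}\asymp\frac{|I|}h,\qquad |\arg(\Gamma'/i)|\le\frac1{10}. \tag{15}$$

This holds on $[0,1]$. Suppose $\Gamma[0,t_*)\subset E$, with $t_*\ge1$. By continuity, $|\Gamma|\le2R_0$ up to a time slightly beyond $t_*$. Then (14) and the chain rule give (15) up to that time. For small $\eta_0$, the points $1,\Gamma(t),\Gamma(t-1),\dots$ are consequently $S$-separated. Proposition 5(i) gives $\Gamma(t)\in E$ up to that time, which proves the claim.

By Proposition 5(ii), every point within distance $R$ of $\Gamma[N,N+1]$ is good.

*Step 2: harmonic measure.* Let $I_k=\operatorname{Im}\Gamma[k,k+1]$. These are consecutive intervals, with $|I_{k+1}|\asymp|I_k|$. Suppose $y\in I$ is at least $h/\sqrt\eta$ from the ends of $I$. The point $h+iy$ is within bounded hyperbolic distance of $\Gamma[0,1]$, so (15) gives
$$\omega(\phi_k(h+iy),I_k)\ge1-C_N\sqrt\eta\qquad(k\le N).$$
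Poisson's formula in $\{x>h\}$ now yields
$$\omega(\phi_kz,I_k)\ge\omega(z,I)-C_N\sqrt\eta. \tag{16}$$
In particular $\omega(\phi z,I_1)\ge0.7$, so $\omega(\phi z,I)\le0.3$. Harnack's inequality gives $d(z,\phi z)\ge\log(8/3)$.

*Step 3: distortion independent of $N$.* Put $v=\operatorname{Re}\phi_{N-1}$. By (15) and Harnack's inequality, $v=O_N(h)$ on $h+i(I_0\cup I_1\cup I_2)$. Separate this segment from the rest in the Herglotz representation of $v$ in $\{x>h\}$. We obtain $v=v_0+O_N(h)$ and a number $A\ge0$ such that
$$v_0(\zeta)\asymp A(\operatorname{Re}\zeta-h)\quad\text{on }Q=\{\operatorname{Im}\zeta\in I_1,\ h<\operatorname{Re}\zeta\le|I_1|\}.$$

Take $M$ large in terms of $N$, and $K$ large in terms of $M$. For $\zeta\in\Gamma[1,2]$, iterating (14) gives
$$\frac{v(\zeta+Mh)}{\operatorname{Re}\zeta+Mh}\asymp\frac{v(\zeta)}{\operatorname{Re}\zeta}\ge c_N.$$
It follows that $A\ge c_N'$, and that the term $O_N(h)$ is negligible on the part of $Q$ where $\operatorname{Re}\zeta\ge Mh$. Thus $v(\zeta)\asymp A\operatorname{Re}\zeta$ on that part, and also on $\Gamma[1,2]$.

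The point $\phi(z)$ lies in that part of $Q$. Indeed $\omega(\phi z,I_1)\ge0.7$, and boundedness of $T$ gives $\operatorname{Re}\phi(z)\ge c\operatorname{Re}z=ch/\eta$. Hence
$$\operatorname{Re}\Gamma\asymp Ah\ \text{ on }[N,N+1],\qquad \operatorname{Re}z'\ge cA\operatorname{Re}z.$$

*Step 4: the new base.* Put $e'=c_1Ah+i\operatorname{Im}\Gamma(N)$, where the constant $c_1$ is so small that $\operatorname{Re}e'/\operatorname{Re}z'\le\eta/4$. Then
$$d(\phi e',\Gamma(N+1))\le d(e',\Gamma(N))\le C.$$
So the segment $[e',\phi e']$ lies within a distance of $\Gamma[N,N+1]$ that is independent of all the parameters. Take $R$ to be this distance. Then $e'$ is a base by Step 1. The interval $I(e')$ differs from $I_N$ by length $O(Ah)=O(\eta\operatorname{Re}z')$, so (16) gives the last assertion. ∎

It remains to start the iteration. The transition between the two half-plane coordinates, normalized at $z_k$, tends to the identity. So (9) holds in the new coordinate too.

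Let $a$ stay within bounded distance of $z_k$, and use the isometries $f\mapsto k_a\cdot(f\circ b_a)$ at $a$ and at $a_n$. They transform $T^n$ into $f\mapsto W\cdot(f\circ\varphi)$ with $\varphi(0)=0$. By §6.1, $|\varphi'(0)|\to1$ and $|W|\to1$ locally uniformly. The induced map on $K$-jets is therefore asymptotically isometric, so $\gamma_{K,n}(a)\to1$. All such points are eventually good.

Choose $\eta\le\eta_0$ with $2C_N\sqrt\eta\le0.1$. For large $k$, let $e$ and $z$ correspond to $\zeta=\eta/100$ and $\zeta=1/100+i/2$ in (9). Then $e$ is a base and $\omega(z,I(e))\ge0.9$.

Lemma 6 can now be applied indefinitely, because the total loss of harmonic measure is at most $2C_N\sqrt\eta$. It gives
$$d(\phi_{jN}z,\phi_{jN+1}z)\ge\log(8/3)\quad\text{for all }j.$$
This contradicts zero step and completes the proof of the Theorem. ∎
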